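\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Asymptotic stability without the Fermi golden rule]{Asymptotic stability without the Fermi golden rule for standing waves of the single and double power one dimensional nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

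\begin{abstract}
We prove asymptotic stability in the energy space for standing waves of the one dimensional nonlinear Schr\"odinger equation, far from the integrable case. For the single power $|u|^{p-1}u$, the result holds for every $p\in(2,9/2]\setminus\{3\}$ and for all but countably many $p\in(2,5)$. For two focusing powers $2<p<q\leq 9/2$, it holds at every frequency. For large classes of other double powers, it holds at all but countably many orbitally stable frequencies. No spectral property and no Fermi golden rule is assumed. The main new ingredient is a damping mechanism which works for internal modes of arbitrarily low frequency: the mode forces the solution to vanish in its far tail, and at these zeros a non-polynomial nonlinearity has to radiate.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the long time behavior of solutions of
\begin{equation}\label{eq:nls}
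i\partial_tu+\partial_x^2u+f(u)=0,\qquad f(u)=a_p|u|^{p-1}u+a_q|u|^{q-1}u,
\end{equation}
where $u:\R_t\times\R_x\to\mathbb C$, $2<p<q$, $a_p\in\R\setminus\{0\}$ and $a_q\in\R$. The \emph{single power} case $a_p>0$, $a_q=0$ is included. We call $f$ \emph{polynomial} if all the exponents which are actually present are odd integers.

Equation \eqref{eq:nls} is locally well-posed in $H^1(\R)$ and preserves the mass, the momentum and the energy (see \cite{Ca03}). For $\omega$ in an interval $(0,\omega^*)$ it has standing waves $e^{i\omega t}\phi_\omega(x)$, where $\phi_\omega$ is the even positive decaying solution of
\begin{equation}\label{eq:ode}
-\phi''+\omega\phi-f(\phi)=0.
\end{equation}
Their orbital stability is entirely understood. After the works of Ohta \cite{Oh95} and Maeda \cite{Ma08}, the classification was completed by Kfoury, Le Coz and Tsai \cite{KLT} (see also Hayashi \cite{Ha21}). The orbitally stable frequencies are those at which the \emph{slope} $\partial_\omega\norm{\phi_\omega}_{L^2}^2$ is positive, and they form an interval.

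Orbital stability does not tell where a perturbed wave goes. The simulations of \cite[Section 6]{KLT} show long-lived oscillations around stable profiles, and the soliton resolution conjecture predicts that they eventually die out. We say that $\phi_{\omega_0}$ is \emph{asymptotically stable} if it is orbitally stable and if, for every $u(0)$ close enough to $\phi_{\omega_0}$ in $H^1(\R)$, there exist $\omega_+>0$, $b_+\in\R$ and functions $\Theta,\sigma\in C^1([0,\infty),\R)$ such that
\[
e^{-i\Theta(t)}u(t,x+\sigma(t))\longrightarrow e^{ib_+x}\phi_{\omega_+}(x)\quad\text{as }t\to+\infty,\text{ locally uniformly in }x.
\]
In the energy space the convergence is in general only local, because arbitrarily small solitary waves may be emitted.

The obstruction to asymptotic stability comes from the linearized equation. Let
\[
L_+=-\partial_x^2+\omega-f'(\phi_\omega),\qquad L_-=-\partial_x^2+\omega-f(\phi_\omega)/\phi_\omega,
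\]
and consider the system
\begin{equation}\label{eq:E}
L_+v=\tau w,\qquad L_-w=\tau v.
\end{equation}
A number $\tau\in(0,\omega)$ for which \eqref{eq:E} has a non-zero bounded solution is an \emph{internal mode}. If this happens for $\tau=\omega$, there is a \emph{resonance}. An internal mode $\lambda$ yields undamped linear oscillations. Following Sigal \cite{Si93}, Buslaev and Perelman \cite{BP95} and Soffer and Weinstein \cite{SW99}, one expects the nonlinearity to damp them through the first harmonic $n\lambda$ which exceeds $\omega$. This requires a coupling coefficient of order $n$ to be non-zero, a condition known as the \emph{Fermi golden rule}. For a given equation it is hard to check even when $n=2$. Moreover, $n$ becomes arbitrarily large near a change of stability, where $\lambda\to0$.

To our knowledge, the unconditional results for \eqref{eq:nls} in the presence of an internal mode concern perturbations of the cubic equation. Martel treated small waves of the focusing cubic-quintic equation \cite{Ma24}, Rialland \cite{Ri24b} considered other near-cubic nonlinearities, and Cuccagna and Maeda \cite{CM1} dealt with single powers $0<|p-3|\ll1$. Some powers with a Fermi golden rule of order three or four are studied in \cite{CM2}, where the numerical description of the spectrum by Chang, Gustafson, Nakanishi and Tsai \cite{CGNT} is taken as a hypothesis. For waves without internal mode, see \cite{CG23,Ma22,Ri24a}. The cubic equation itself is not asymptotically stable in the above sense, because of its two-soliton bound states.

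Our aim is to leave the perturbative regime and to dispense with the Fermi golden rule. We obtain the following.

\begin{theorem}\label{thm:main}
There exists a countable set $\mathcal E\subset(9/2,5)$ such that the following holds for $2<p<q$.
\begin{enumerate}
\item Assume that $a_p>0$ and $a_q=0$. If $p<5$ and $p\notin\mathcal E\cup\{3\}$, then $\phi_\omega$ is asymptotically stable for every $\omega>0$.
\item Assume that $a_p>0$ and $a_q>0$.
\begin{enumerate}
\item If $q\leq 9/2$, then $\phi_\omega$ is asymptotically stable for every $\omega>0$.
\item If $p<5$, $p\notin\mathcal E$ and $f$ is not polynomial, then $\phi_\omega$ is asymptotically stable for all but countably many orbitally stable $\omega$.
\end{enumerate}
\item Assume that $a_p>0$ and $a_q<0$. If $p<5$ and $p\notin\mathcal E\cup\{3\}$, then $\phi_\omega$ is asymptotically stable for all but countably many $\omega$ such that
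\begin{equation}\label{eq:range}
(p-2)a_p+(q-2)a_q\phi_\omega(0)^{q-p}>0.
\end{equation}
\item Assume that $a_p<0$ and $a_q>0$. If $p\leq3$, $q<5$ and $q\notin\mathcal E\cup\{3\}$, then $\phi_\omega$ is asymptotically stable for all but countably many orbitally stable $\omega$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} follows from an exact count of the internal modes (Proposition \ref{prop:count}) and from a general result, which needs some terminology. A frequency $\omega$ is \emph{admissible} if the slope is positive, there is no resonance, and one of the following holds:
\begin{itemize}
\item there is no internal mode;
\item there is exactly one internal mode $\lambda$, its eigenfunction is even and unique up to a factor, and $\omega/\lambda\notin\mathbb N$.
\end{itemize}
A \emph{breather} is an even $H^1$ solution of \eqref{eq:nls} whose modulus is periodic and not constant in time. Finally, $\mathcal A$ is the set of $t\in(0,1/2]$ such that
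\[
\frac1t\in\mathbb N\qquad\text{or}\qquad\frac{1-\sqrt{1-kt}}{1-\sqrt{1-k't}}\in\mathbb Q\ \text{ for some integers }1\leq k<k'<\frac1t.
\]
These quotients are non-constant analytic functions of $t$, so $\mathcal A$ is countable.

\begin{theorem}\label{thm:general}
Let $2<p<q$ and let $\omega_0$ be admissible.
\begin{enumerate}
\item The wave $\phi_{\omega_0}$ is asymptotically stable if and only if it is not a limit in $H^1$ of initial data of breathers.
\item It is asymptotically stable if there is no internal mode, or if $f$ is not polynomial and $2\lambda>\omega_0$.
\item If $f$ is not polynomial and $\lambda/\omega_0\notin\mathcal A$, it is asymptotically stable unless $\omega_0$ belongs to a countable set depending only on $f$. This set is empty for a single power.
\end{enumerate}
\end{theorem}

Here is the idea of the proof. We continue the internal mode into a family of exact, localized, time periodic solutions of \eqref{eq:nls} with a forcing $\Gamma(t)\delta_0$. The forcing is what is needed to cancel the radiation at all harmonics at once. We show that every solution near $\phi_{\omega_0}$ approaches this family, with $\Gamma\in L^2(dt)$. It then remains to see that $\Gamma\not\equiv0$ when the amplitude $r$ of the mode is not zero. The mode decays more slowly in $x$ than $\phi_\omega$. At a distance of order $\log(1/r)$ the oscillating part of the solution therefore catches up with $\phi_\omega$, and the solution has zeros. Since $f$ is not smooth at the origin, these zeros excite high harmonics, with explicit amplitudes which the smooth core of the wave cannot compensate.

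We borrow several tools. The conjugation identity of Section \ref{sec:count} is due to \cite{CGNT} for single powers and was extended in \cite{Ma22,Ri24a}. The virial estimate of Section \ref{sec:virial} is of the type introduced by Kowalczyk, Martel and Mu\~noz \cite{KMM}. Combining it with a refined profile and a smoothing estimate is the strategy of \cite{CM1}. What we add is the exact forced profile, the estimate of the forcing, the argument on zeros, and the count of the modes.

We do not treat $p\leq2$ or waves with several internal modes, and for polynomial $f$ with an internal mode we only obtain the criterion (1). We do not know whether asymptotic stability really fails anywhere on the countable exceptional sets. For orbital stability questions in higher dimension and at zero frequency, we refer to \cite{FH26,LRN}.

The plan is the following. Section \ref{sec:prelim} gathers properties of the profiles and of \eqref{eq:E}, and the internal modes are counted in Section \ref{sec:count}. The periodic profiles are constructed in Section \ref{sec:profile}, and in Section \ref{sec:forcing} we prove that their forcing does not vanish. The dynamics is studied in Section \ref{sec:dynamics}, which proves Theorem \ref{thm:general}. Theorem \ref{thm:main} is deduced in Section \ref{sec:cases}.

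\section{Preliminaries}\label{sec:prelim}

We write $\langle g,h\rangle=\Re\int_\R g\bar h$ and $\langle x\rangle=\sqrt{1+x^2}$. As $p>2$, the map $f:\R^2\to\R^2$ is of class $C^2$. Its differential is denoted by $Df$.

\subsection{The profile equation}

Let $\phi=\phi_\omega$ and $\kappa=\sqrt\omega$. For $x>0$ we have $\phi'<0$ and $\phi=c_0e^{-\kappa x}(1+O(e^{-\kappa x}))$ with $c_0>0$. The first integral of \eqref{eq:ode} reads
\begin{equation}\label{eq:first}
(\phi')^2=\phi^2(\omega-V),\qquad V=V_p+V_q,\qquad V_p=\frac{2a_p}{p+1}\phi^{p-1},\quad V_q=\frac{2a_q}{q+1}\phi^{q-1}.
\end{equation}
The operator $L_-$ is non-negative, $\ker L_-=\R\phi$, $\ker L_+=\R\phi'$, $L_-(x\phi)=-2\phi'$ and $L_+\partial_\omega\phi=-\phi$. When the slope is positive, $\phi$ is orbitally stable and
\begin{equation}\label{eq:coercive}
\langle L_+g,g\rangle>0\quad\text{for all real }g\in H^1\setminus\{0\}\text{ orthogonal to }\phi\text{ and }x\phi,
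\end{equation}
see \cite{GSS,We85,We86}.

Since $L_+$ has no even kernel, the analytic implicit function theorem applies to the equation for $e^{\kappa x}\phi\in C_b([0,\infty))$. This function therefore extends holomorphically to nearby complex values of $(\omega,p,a_p,a_q)$, and stays bounded away from zero.

\subsection{The linearized system}

In the unknowns $v_\pm=v\pm w$, system \eqref{eq:E} is a perturbation of $-v_\pm''+(\omega\mp\tau)v_\pm=0$ by a matrix potential of size $O(e^{-\kappa|x|})$. Its solutions have the same asymptotics at $+\infty$ as those of the unperturbed system. In particular, for $\tau>0$ there is a unique \emph{fast solution} $(v_f,w_f)\sim(1,-1)e^{-\sqrt{\omega+\tau}\,x}$. For $\tau\geq\omega$, every solution tending to zero at $+\infty$ is a multiple of it.

\begin{lemma}\label{lem:fast}
For every $\tau>0$ we have $w_f(0)<0<w_f'(0)$.
\end{lemma}

\begin{proof}
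The functions $h_+=-\phi'$ and $h_-=\phi$ are positive on $(0,\infty)$ and satisfy $L_\pm h_\pm=0$. Integration from $+\infty$ gives
\begin{equation}\label{eq:volterra}
h_+^2\Big(\frac{v_f}{h_+}\Big)'=\tau\int_x^\infty h_+w_f,\qquad h_-^2\Big(\frac{w_f}{h_-}\Big)'=\tau\int_x^\infty h_-v_f .
\end{equation}
We have $v_f>0>w_f$ for large $x$. If this holds on $(x_0,\infty)$ with $x_0>0$, then $v_f/h_+$ decreases and $w_f/h_-$ increases there, so it also holds at $x_0$. It thus holds on $(0,\infty)$. The second identity and $\phi'(0)=0$ give the result.
\end{proof}

In particular there are no embedded eigenvalues. For critical and supercritical single powers, this was proved in \cite{Pe01,KS06}.

\section{Counting the internal modes}\label{sec:count}

\begin{proposition}\label{prop:count}
Let the slope be positive at $\omega$.
\begin{enumerate}
\item Assume that $a_p>0$ and \eqref{eq:range} holds, or that $a_p<0<a_q$ and $p\leq3$. Then \eqref{eq:E} has a non-zero bounded solution for at most one $\tau\in(0,\omega]$. This solution is even and unique up to a factor.
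\item Assume that $a_p>0$, $a_q\geq0$, and that $f$ is not the single cubic power. Then there is exactly one internal mode $\lambda$ and no resonance. If the exponents present in $f$ are at most $9/2$, then $2\lambda>\omega$.
\end{enumerate}
\end{proposition}

We first transform the system. Let $\alpha=(p-1)/2>1/2$, $\beta=(q-1)/2$ and $D=\frac12\phi\frac d{d\phi}$, so that $DV_p=\alpha V_p$ and $DV_q=\beta V_q$. Let $y=-\phi'/\phi$. On functions of $\phi$ we have $\partial_x=-2yD$, and \eqref{eq:first} gives
\[
y^2=\omega-V,\qquad y'=DV,\qquad y''=-2yD^2V.
\]
Let $S=\partial_x+y$ and $S^*=-\partial_x+y$, and define $M_\pm=-\partial_x^2+\omega+Q_\pm$ by
\[
Q_+=(D-1)V,\qquad Q_-=-(2D-1)(D-1)V.
\]
Then $L_-=S^*S$, $L_+=L_-+y''/y-2y'$ and $M_+=SS^*$. Expanding the products, one finds
\[
SL_+S^*=\partial_x^4-\partial_x(2y^2+y''/y)\partial_x+y^4-3(yy')'
\]
and then the conjugation identity
\begin{equation}\label{eq:conj}
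S^2L_+S^*=M_+M_-S.
\end{equation}
Hence $S^2L_+L_-=M_+M_-S^2$ and, by duality, $L_-L_+S^{*2}=S^{*2}M_-M_+$. The kernel of $S^2$ is spanned by $\phi$ and $x\phi$, which are annihilated by $L_+L_-$. The kernel of $S^{*2}$ contains no non-zero bounded function. For $\tau>0$, the maps $w\mapsto W=S^2w$ and $Z\mapsto v=S^{*2}Z$ are therefore parity preserving injections between the bounded solutions of \eqref{eq:E} and those of
\begin{equation}\label{eq:E2}
M_-W=\tau Z,\qquad M_+Z=\tau W.
\end{equation}

Both $M_\pm$ are positive definite. This is clear for $M_+$. For $M_-$, it follows from $M_+M_-M_+=S^2L_+S^{*2}$ and \eqref{eq:coercive}, since the range of $S^{*2}$ is orthogonal to $\phi$ and $x\phi$.

\begin{lemma}\label{lem:max}
Under the assumptions of Proposition \ref{prop:count}(1), let $0<\tau\leq\omega$. If $(W,Z)$ is a bounded solution of \eqref{eq:E2} on $[0,\infty)$ with $W(0),Z(0)\geq0$, then $W,Z\geq0$.
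\end{lemma}

\begin{proof}
We first construct $h\in C^{1,1}([0,\infty))$, positive on $(0,\infty)$, with $h(0)=0<h'(0)$ and with a positive limit at infinity, such that $(M_\pm-\omega)h\geq0$, strictly for small $x>0$. We have
\[
(M_+-\omega)y=y\,(2D-1)(D+1)V,\qquad (M_--\omega)y=y\,(3D-1)V.
\]
Let $a_p>0$. The first expression is positive by \eqref{eq:range}. So is the second, because $\frac{3t-1}{(2t-1)(t+1)}$ is positive and decreasing for $t>1/2$. We take $h=y$.

Let $a_p<0<a_q$ and $\alpha\leq1$. Then $V\geq0$ on an interval $[0,x_0]$ and $V<0$ beyond. On $(0,x_0]$ we have $V_q\geq|V_p|$, both expressions are positive, and we take $h=y$. For $x\geq x_0$ we continue $h$ by $h'/h=Q_+/y$, which matches $y'/y$ at $x_0$. There $|V_p|\geq V_q$, so
\[
Q_+\geq(\beta-\alpha)V_q\geq0,\qquad DQ_+\geq(\beta-\alpha)(\alpha+\beta-1)V_q\geq0.
\]
Consequently
\[
\frac{h''}h=-2DQ_++Q_+\frac{-V}{\omega-V}\leq Q_+-2DQ_+=Q_-\leq Q_+,
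\]
as required.

Now let $c=\sup_{x>0}\max(-W/h,-Z/h)<\infty$, and suppose that $c>0$. The functions $W_1=W+ch$ and $Z_1=Z+ch$ are non-negative. They satisfy $M_-W_1\geq\tau Z_1$ and $M_+Z_1\geq\tau W_1$, strictly for small $x>0$. By the strong maximum principle and Hopf's lemma, $W_1/h$ and $Z_1/h$ are bounded away from zero on bounded sets.

At infinity, $W_1$ and $Z_1$ have a common limit, which is positive if $\tau<\omega$. If $\tau=\omega$, then $Y=W_1+Z_1>0$ satisfies $Y''\leq Ce^{-\kappa x}Y$. Were its limit zero, we would get $Y(x)\leq C\int_x^\infty(x'-x)e^{-\kappa x'}Y(x')\,dx'$, and hence $Y=0$ for large $x$. The limit is thus always positive, which contradicts the definition of $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
By Lemma \ref{lem:max}, a bounded solution of \eqref{eq:E2} with $W(0)=Z(0)=0$ is zero. In particular, all bounded solutions are even.

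Since $M_\pm$ are positive definite, the even solutions of $M_\pm h=0$ have no zero. The argument of \eqref{eq:volterra} then shows that the fast solution of \eqref{eq:E2} satisfies
\[
W_f(0)>0>Z_f(0),\qquad W_f'(0)<0<Z_f'(0).
\]
Suppose that an even bounded solution has $W(0)>0>Z(0)$. Choose $c>0$ such that $(W_1,Z_1)=(W,Z)-c(W_f,Z_f)$ satisfies $W_1(0)\geq0\geq Z_1(0)$ with at least one equality. If $W_1(0)=0$, Lemma \ref{lem:max} gives $W_1\leq0$, whereas $W_1'(0)>0$. If $Z_1(0)=0$, it gives $Z_1\geq0$, whereas $Z_1'(0)<0$. Both are impossible.

Hence $W(0)Z(0)\geq0$ for every bounded solution. The bounded solutions thus form a space of dimension at most one, spanned by a pair of positive functions. Two solutions $(W,Z)$ and $(\tilde W,\tilde Z)$ with different values of $\tau$ satisfy $\int(W\tilde Z+Z\tilde W)=0$, so they cannot both be positive. This proves (1).

For (2), let $B=(M_--M_+)/2$ and
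\[
M=(M_++M_-)/2=-\partial_x^2+\omega-(D-1)^2V.
\]
Since $(D-1)^2V>0$, the operator $M$ has an eigenvalue below $\omega$. For $\tau\geq0$, the bottom $e(\tau)$ of the spectrum of $M-B(M+\tau)^{-1}B$ is therefore an eigenvalue, and $e(\tau)<\omega$. It is continuous in $\tau$, and $e(0)>0$ because $M\pm B$ are positive definite. Thus $e(\lambda)=\lambda$ for some $\lambda\in(0,\omega)$. If $Y$ is a corresponding eigenfunction, then $W+Z=Y$ and $W-Z=-(M+\lambda)^{-1}BY$ define a solution of \eqref{eq:E2}. By (1), there is no other mode and no resonance.

From $\lambda\langle W,Z\rangle=\langle M_-W,W\rangle=\langle M_+Z,Z\rangle$ we obtain
\begin{equation}\label{eq:lower}
\lambda^2\geq\inf\operatorname{spec}(M_+)\,\inf\operatorname{spec}(M_-).
\end{equation}
Moreover, for $t>0$,
\[
\frac{M_+\phi^t}{\phi^t}=(1-t^2)\omega+(t+1)(t+D-1)V,\qquad\frac{M_-\phi^t}{\phi^t}=(1-t^2)\omega+(t+1-D)(t+2D-1)V.
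\]
Taking $t=1/2$ gives $M_+\geq\frac34\omega$. If the exponents are at most $9/2$, taking $t=3/4$ gives $M_-\geq\frac7{16}\omega$. Then $\lambda^2\geq\frac{21}{64}\omega^2>\frac14\omega^2$.
\end{proof}

\section{The periodic profiles}\label{sec:profile}

In this section and the next, $\omega_0$ is admissible and has an internal mode $\lambda_0$, with eigenfunction $(v_0,w_0)$. Note that $\lambda_0\langle v_0,w_0\rangle=\langle L_-w_0,w_0\rangle>0$. Let $K\geq1$ be the integer such that
\[
K\lambda_0<\omega_0<(K+1)\lambda_0 .
\]
For $(\omega,\mu)$ near $(\omega_0,\lambda_0)$, we look for $\Phi(\theta,x)=\sum_{n\in\mathbb Z}\Phi_n(x)e^{-in\theta}$, with real $\Phi_n$, such that
\begin{gather}
i\mu\partial_\theta\Phi+\partial_x^2\Phi-\omega\Phi+f(\Phi)=0\quad\text{for }x>0,\label{eq:per}\\
\Phi_n'(0)=0\ \text{ for }|n|\leq K,\qquad\Phi_n'(0)=\Phi_{-n}'(0)\ \text{ for }n>K.\label{eq:bc}
\end{gather}
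The \emph{forcing} $\Gamma=2\partial_x\Phi(\cdot,0)$ is then real, and contains only harmonics $|n|>K$.

Fix $0<a<\sqrt{\omega_0-K\lambda_0}$. Let $X_a^l$ be the space of functions $W$ with real Fourier coefficients such that $e^{ax}W\in C_0([0,\infty),H^l(\mathbb T))$. For $F\in X_a^l$, the equation $(-i\mu\partial_\theta-\partial_x^2+\omega)W=F$ has a unique decaying solution $W=G_{\omega,\mu}F$ satisfying \eqref{eq:bc}. With $\xi_n=|\omega-n\mu|^{1/2}$, it is given by
\begin{equation}\label{eq:green}
\begin{aligned}
W_n(x)&=-\int_x^\infty\frac{\sin\xi_n(x'-x)}{\xi_n}F_n(x')\,dx'&&(n>K),\\
W_n(x)&=\int_0^\infty\frac{e^{-\xi_n|x-x'|}+e^{-\xi_n(x+x')}}{2\xi_n}F_n(x')\,dx'-\mathbf 1_{n<-K}\frac{W_{-n}'(0)}{\xi_n}e^{-\xi_nx}&&(n\leq K).
\end{aligned}
\end{equation}
Here $\xi_n$ is comparable to $\langle n\rangle^{1/2}$. Differentiating the kernels in $(\omega,\mu)$ costs a factor $\langle n\rangle^{1/2}$ and a linear factor in the space variables, which the exponentials absorb. It follows that:
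\begin{itemize}
\item $G:X_a^l\to X_a^{l+1/2}$ and $\partial_xG:X_a^l\to X_a^l$ are bounded and strongly continuous in $(\omega,\mu)$;
\item $G:X_a^l\to X_a^l$ and $\partial_xG:X_a^{l+1/2}\to X_a^l$ are strongly $C^1$ in $(\omega,\mu)$, hence Lipschitz in norm.
\end{itemize}

Let $\Xi=v_0\cos\theta-iw_0\sin\theta$. One of the numbers $\Xi_{\pm1}(0)$ is non-zero. We call its index $n_0$ and normalize $\Xi_{n_0}(0)=1$. Let $Y_a=\{W\in X_a^1:W_{n_0}(0)=0\}$.

\begin{lemma}\label{lem:inv}
The map $(\nu,W)\mapsto W-G_{\omega_0,\lambda_0}\big(Df(\phi_{\omega_0})W+i\nu\partial_\theta\Xi\big)$ is an isomorphism from $\R\times Y_a$ onto $X_a^1$.
\end{lemma}

\begin{proof}
The operator $G\,Df(\phi)$ is compact, since $Df(\phi)$ decays and $G$ gains regularity in both variables. The map is thus Fredholm of index zero.

Let $(\nu,W)$ be in its kernel. Then $L_+W_0=0$ and $W_0'(0)=0$, so $W_0=0$. For $n\geq2$, the pair $(v,w)=(W_n+W_{-n},W_n-W_{-n})$ is a decaying solution of \eqref{eq:E} with $\tau=n\lambda_0$. If $n\leq K$, its even extension solves \eqref{eq:E} on $\R$, so it is zero by admissibility. If $n>K$, it is a multiple of the fast solution and $w'(0)=0$, so it is zero by Lemma \ref{lem:fast}.

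For $n=1$, we have $L_+v-\lambda_0w=\nu w_0$ and $L_-w-\lambda_0v=\nu v_0$. Pairing with $(v_0,w_0)$ gives $\nu=0$. Therefore $W\in\R\Xi\cap Y_a=\{0\}$.
\end{proof}

\begin{proposition}\label{prop:profile}
For $\omega$ near $\omega_0$ and small $r\geq0$, problem \eqref{eq:per}--\eqref{eq:bc} has a solution $\mu=\mu(\omega,r)$, $\Phi=\phi_\omega+rW$, where $(\mu,W)\in\R\times(\Xi+Y_a)$ is continuous and equals $(\lambda_0,\Xi)$ at $(\omega_0,0)$. For $z=re^{i\theta}$, set
\[
\Psi(\omega,z)(x)=\Phi(\theta,|x|),\qquad\Gamma(\omega,z)=2\partial_x\Phi(\theta,0).
\]
Then $\Psi$ and $\partial_x\Psi$ are $C^1$ functions of $(\omega,z)$ with values in $e^{-a|x|}L^\infty(\R)$, the functions $\Gamma$ and $\mu z$ are $C^1$, and
\begin{equation}\label{eq:Psi}
iD_z\Psi[i\mu z]+\partial_x^2\Psi-\omega\Psi+f(\Psi)=\Gamma\delta_0 .
\end{equation}
At $z=0$, $\Gamma$ and its differential vanish, and $D_z\Psi(\omega_0,0)[z]=v_0\Re z-iw_0\Im z$.
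\end{proposition}

\begin{proof}
We argue as Crandall and Rabinowitz \cite{CR}. The equation to be solved is
\begin{equation}\label{eq:fixed}
W-G_{\omega,\mu}H(\omega,r,W)=0,\qquad H(\omega,r,W)=\int_0^1Df(\phi_\omega+trW)W\,dt .
\end{equation}
Composition with $f$ is a $C^1$ map on $X_a^1$. The left side of \eqref{eq:fixed} and its derivative in $(\mu,W)$ are thus continuous, and the left side is $C^1$ in all variables for $r>0$. By Lemma \ref{lem:inv} and the implicit function theorem, there is a locally unique continuous solution, which is $C^1$ for $r>0$. By uniqueness, it does not change when $a$ is decreased. At $r=0$ it consists of the internal mode $\lambda(\omega)$ and its eigenfunction $\Xi_\omega$, which contains only the harmonics $\pm1$.

We have $r\partial_rH=Df(\Phi)W-H$ and $r\partial_\omega H=(Df(\Phi)-Df(\phi_\omega))\partial_\omega\phi_\omega$. Both tend to zero in $X_a^1$ with $r$. Hence $r\partial_{r}(\mu,W)$ and $r\partial_\omega(\mu,W)$ tend to zero as well.

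Next, $\partial_\theta H=Df(\Phi)\partial_\theta W$, and $Df(\Phi)$ is bounded in $H^1(\mathbb T)$. It is therefore a multiplier on $H^{1/2}(\mathbb T)$ and on $H^1(\mathbb T)$. Using twice the smoothing property of $G$, we find that $W$, $H$ and $\partial_xW=\partial_xG\,H$ are continuous with values in $X_a^2$. It follows that $\partial_xW$ is $C^1$ with values in $X_a^1$ for $r>0$, and that $r\partial_r\partial_xW$ and $r\partial_\omega\partial_xW$ tend to zero with $r$.

Since $H^1(\mathbb T)\subset C(\mathbb T)$ and $r\Xi_\omega$ is linear in $z$, these facts give the $C^1$ regularity up to $z=0$ and the value of $D_z\Psi$ there. The statement on $\Gamma$ follows from $\partial_x\Xi_\omega(\cdot,0)=0$.
\end{proof}

\section{The forcing does not vanish}\label{sec:forcing}

The purpose of this section is the following result.

\begin{proposition}\label{prop:forcing}
Assume that $f$ is not polynomial and that $\lambda_0/\omega_0\notin\mathcal A$. If $K\geq2$ and $a_q\neq0$, assume also that $\omega_0$ is outside a countable set depending only on $f$. Then for $\omega$ near $\omega_0$ and small $r>0$, the function $\theta\mapsto\Gamma(\omega,re^{i\theta})$ is not identically zero.
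\end{proposition}

Let $s$ be the smallest exponent present in $f$ which is not an odd integer. We write $\lambda=\lambda(\omega)$ and $\kappa_n=\sqrt{\omega-n\lambda}$ for $1\leq n\leq K$. All estimates are uniform for $\omega$ near $\omega_0$.

\subsection{The expansion in the amplitude}

We insert the formal series $\phi+\sum_{m\geq1}r^m\Phi^{(m)}$ and $\lambda+\sum_{m\geq1}r^m\mu^{(m)}$ in \eqref{eq:per}. This gives $\Phi^{(1)}=\Xi_\omega$ and, for $m\geq2$,
\begin{equation}\label{eq:formal}
\big(-i\lambda\partial_\theta-\partial_x^2+\omega-Df(\phi)\big)\Phi^{(m)}=F^{(m)}+\sum_{l=1}^{m-1}i\mu^{(l)}\partial_\theta\Phi^{(m-l)} .
\end{equation}
Here $F^{(m)}$ is the coefficient of $r^m$ in the pointwise Taylor expansion of $f(\phi+\sum_{l<m}r^l\Phi^{(l)})$. As long as $F^{(m)}$ decays exponentially, Lemma \ref{lem:inv} with a small $a$ determines $\mu^{(m-1)}$ and $\Phi^{(m)}\in Y_a$ satisfying \eqref{eq:bc}. The function $\Phi^{(m)}$ is a trigonometric polynomial of degree at most $m$.

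The next lemma singles out the term of the expansion which catches up with $\phi$ first.

\begin{lemma}\label{lem:formal}
Under the assumptions of Proposition \ref{prop:forcing}, there exist integers $j\geq1$ and $1\leq k\leq K$ with the following property. Let $\gamma=(\kappa-\kappa_k)/j$, and let $N$ be the largest integer such that $N\gamma<s\kappa$ at $\omega=\omega_0$. Then for $1\leq m\leq N$, the function $\Phi^{(m)}$ is well defined, is $O(e^{-cx})$, and satisfies
\begin{equation}\label{eq:tail}
\Phi^{(m)}=\mathbf 1_{m=j}\,c_*e^{-ik\theta-\kappa_kx}+O\big(e^{(m\gamma-\kappa-c)x}\big),
\end{equation}
where $c>0$, and $c_*=c_*(\omega)$ is real, continuous and non-zero.
\end{lemma}

\begin{proof}
We proceed by induction on $m$ and update $(j,k)$ along the way. Comparisons between exponents are made at $\omega_0$. The constant $c$ and the neighborhood of $\omega_0$ may shrink at each step.

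We have $\Phi^{(1)}=c_*e^{-i\theta-\kappa_1x}+O(e^{-\kappa x})$. If $c_*$ were zero, the even eigenfunction would be a multiple of the fast solution, against Lemma \ref{lem:fast}. So we start with $j=k=1$.

Assume that the bounds hold at all orders below $m$, and that $m\gamma<s\kappa$. Since $|\Phi^{(l)}|\leq Ce^{l\gamma x}\phi$, a power of exponent $d\in\{p,q\}$ contributes $O(e^{(m\gamma-d\kappa)x})$ to $F^{(m)}$. This decays exponentially if $d\geq s$. If $d$ is an odd integer, the contribution is a sum of products of decaying functions, and it decays too. Thus $\Phi^{(m)}$ is well defined and is $O(e^{-cx})$. If $m\gamma\geq\kappa$, this already gives \eqref{eq:tail}.

Let $m\gamma<\kappa$. The right side of \eqref{eq:formal} and $Df(\phi)\Phi^{(m)}$ are $O(e^{(m\gamma-\kappa-c)x})$. By \eqref{eq:green},
\[
\Phi^{(m)}=\sum_{\substack{1\leq n\leq K\\ \kappa_n\leq\kappa-m\gamma}}c_{m,n}(\omega)e^{-in\theta-\kappa_nx}+O\big(e^{(m\gamma-\kappa-c)x}\big).
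\]
The equality $\kappa_n=\kappa-m\gamma$ is impossible, because $m\neq j$ and $\lambda_0/\omega_0\notin\mathcal A$.

The coefficients
\[
c_{m,n}=\frac1{\kappa_n}\int_0^\infty\cosh(\kappa_nx)\,(-\partial_x^2+\kappa_n^2)\Phi^{(m)}_n\,dx
\]
are analytic in $\omega$. Indeed, the Fourier coefficients of $F^{(m)}$ are polynomials in those of the $\Phi^{(l)}$, multiplied by powers of $\phi$. All the estimates leave room in the exponents, so the construction extends holomorphically to complex $\omega$ near $\omega_0$.

We discard the frequencies $\omega_0$ which are isolated zeros of some $c_{m,n}$, for either choice of $n_0$. They form a countable set. For a single power nothing is discarded, since by scaling $c_{m,n}$ is a multiple of a power of $\omega$. For $K=1$ nothing is discarded either, since the sum above is empty.

Each $c_{m,n}$ is now either identically zero near $\omega_0$ or non-zero at $\omega_0$. If all of them vanish, \eqref{eq:tail} holds. Otherwise we replace $(j,k)$ by $(m,n)$, where $n$ is the largest index with $c_{m,n}\neq0$. This strictly increases $\gamma$, so \eqref{eq:tail} holds at all orders up to $m$, and we still have $m\gamma<\kappa$. As $\gamma$ never decreases, the induction stops after finitely many steps.
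\end{proof}

Set $\tilde\Phi=\phi+\sum_{m\leq N}r^m\Phi^{(m)}$ and $\tilde\mu=\lambda+\sum_{m<N}r^m\mu^{(m)}$. Define $R$ and $\rho$ by
\[
\rho=c_0e^{-\kappa R}=|c_*|r^je^{-\kappa_kR}.
\]
Then $r$ is comparable to $e^{-\gamma R}$. The function
\[
U=c_0e^{-\kappa x}+c_*r^je^{-ik\theta-\kappa_kx}
\]
has zeros on the line $x=R$, and
\begin{equation}\label{eq:two}
|\tilde\Phi-U|\leq Ce^{-cx}\max(\phi,\rho)\quad\text{for all }x\geq0 .
\end{equation}
To see this, use \eqref{eq:tail} when $x\leq R$ or $m\gamma\leq\kappa$, and use $|\Phi^{(m)}|\leq Ce^{-cx}$ otherwise.

\begin{lemma}\label{lem:high}
There exists $c_1>0$ such that for small $r$ and for $|n|$ larger than a constant,
\begin{equation}\label{eq:high}
\big\|\,[f(\Phi)]_n-[Df(\phi)\Phi]_n-a_s[\,|U|^{s-1}U\,]_n\big\|_{L^1(0,\infty)}\leq C\rho^se^{-c_1R}.
\end{equation}
\end{lemma}

\begin{proof}
We first compare $\Phi$ with $\tilde\Phi$. Take $a<\gamma/4$ small, and $\omega$ so close to $\omega_0$ that $(N+1)\gamma\geq s\kappa-a$. Then $r^{N+1}\leq C\rho^se^{aR}$.

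Up to $O(r^{N+1}e^{-cx})$, the error made by $(\tilde\mu,\tilde\Phi)$ in \eqref{eq:per} is the remainder after order $N$ in the Taylor expansion in $r$ of $f(\tilde\Phi)$. For a polynomial power this remainder is $O(r^{N+1}e^{-cx})$. Any other power extends holomorphically to $|r|\leq ce^{-\gamma x}$, where it is bounded by $C\phi^s$. We distinguish two regions, with $C_0$ a large constant.
\begin{itemize}
\item For $x\leq R-C_0$, Cauchy's estimate bounds the remainder by $C(re^{\gamma x})^{N+1}\phi^s\leq C\rho^se^{aR}$.
\item For $x\geq R-C_0$, the power itself is $O(\rho^se^{-c(x-R)})$ by \eqref{eq:two}. The same bound holds for its Taylor terms of order $m\leq N$, which are $O((re^{\gamma x})^m\phi^s)$.
\end{itemize}
The $\theta$-derivatives obey the same bounds. The error is thus $O(\rho^se^{2aR})$ in $X_a^1$. The left side of \eqref{eq:fixed} has a uniformly Lipschitz local inverse in $(\mu,W)$, so
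\[
\norm{\Phi-\tilde\Phi}_{X_a^1}\leq C\rho^se^{2aR}.
\]
Moreover, $f(\Phi)=f(\tilde\Phi)+Df(\phi)(\Phi-\tilde\Phi)+O(r|\Phi-\tilde\Phi|)$, and $re^{2aR}\leq Ce^{-\gamma R/2}$.

The function $Df(\phi)\tilde\Phi$ and the polynomial powers of $\tilde\Phi$ have no high harmonics. It remains to compare the other powers of $\tilde\Phi$ with $a_s|U|^{s-1}U$. Let $d_0>0$ be small. On $x\geq(1-d_0)R$, \eqref{eq:two} bounds the $L^1$ norm of the difference by
\[
C\rho^se^{s\kappa d_0R-c(1-d_0)R}+C\mathbf 1_{q>s}\,\rho^qe^{q\kappa d_0R}\leq C\rho^se^{-c_1R}.
\]
On $x\leq(1-d_0)R$, we expand the powers of $\tilde\Phi$ and of $U$ in $r$ up to an order $N'$. The Taylor polynomials have no harmonics $|n|>N'$, and the remainders are $O(e^{-N'\gamma d_0R})$. We conclude by fixing $N'$ large.
\end{proof}

\subsection{The contribution of the zeros}

Let $\nu=\kappa-\kappa_k>0$. Then $|U|^{s-1}U=\rho^sg(\varphi,x-R)$, where $\varphi=k\theta$ or $k\theta+\pi$, and
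\[
g(\varphi,x)=e^{-s\kappa x}|1-e^{Z}|^{s-1}(1-e^{Z}),\qquad Z=\nu x-i\varphi .
\]
Let $g_l(x)$ be the coefficient of $e^{-il\varphi}$ in $g$.

\begin{lemma}\label{lem:zero}
For large $|l|$,
\[
\int_\R(1+|lx|)\,|g_l(x)|\,dx\leq C|l|^{-s-2},\qquad\Big|\int_\R g_l(x)\,dx\Big|\geq c|l|^{-s-2}.
\]
\end{lemma}

\begin{proof}
For $|x|\geq1$, the binomial series gives $|g_l(x)|\leq Ce^{(C-\nu|l|)|x|}$. On $\mathbb T\times[-1,1]$, the function $g$ is smooth except at $Z=0$. Near this point $g=g^0+g^1$, where $g^0=-|Z|^{s-1}Z$ and the derivatives of $g^1$ of order $m$ are $O(|Z|^{s+1-m})$.

Decompose dyadically in $|Z|$ and integrate by parts in $\varphi$. The region $|Z|\sim2^{-i}$ contributes at most $C_m2^{-i(s+2)}(1+2^{-i}|l|)^{-m}$ to the first integral, for any $m$. Summing over $i$ gives the upper bound. In the same way, $g^1$ contributes $O(|l|^{-s-3})$.

Up to this error, $\int g_l$ is a constant times the Fourier transform of $g^0$ at a point of size comparable to $|l|$. By homogeneity and rotation covariance in $Z$, this transform has modulus $C_s|\xi|^{-s-2}$ for $\xi\neq0$. If $C_s$ were zero, $g^0$ would be a polynomial. This is not the case, since $s$ is not an odd integer.
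\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:forcing}]
Let $n=kl$, where the integer $l\in[R^3,2R^3]$ is to be chosen, and let $F=f(\Phi)$. By \eqref{eq:green},
\[
\Phi_n'(0)=\int_0^\infty\cos(\xi_nx)F_n(x)\,dx,\qquad\norm{\Phi_{\pm n}}_{L^\infty}\leq Cl^{-1/2}\big(\norm{F_n}_{L^1}+\norm{F_{-n}}_{L^1}\big).
\]
The term $[Df(\phi)\Phi]_{\pm n}$ is a combination of $\Phi_n$ and $\Phi_{-n}$ with integrable coefficients, so it can be absorbed in \eqref{eq:high}. As $e^{-c_1R}$ is smaller than any power of $1/l$, Lemmas \ref{lem:high} and \ref{lem:zero} give
\[
\norm{F_{\pm n}}_{L^1}\leq C\rho^sl^{-s-2},\qquad\norm{[Df(\phi)\Phi]_n}_{L^1}\leq C\rho^sl^{-s-5/2}.
\]
Using also $|\cos\xi_nx-\cos\xi_nR|\leq Cl^{1/2}|x-R|$, we obtain
\[
|\Phi_n'(0)|\geq\rho^sl^{-s-2}\big(c\,|\cos\xi_nR|-Cl^{-1/2}\big).
\]
As $l$ runs through $[R^3,2R^3]$, the number $\xi_{kl}R$ increases by steps $O(R^{-1/2})$, and in total by more than $2\pi$. We may therefore choose $l$ such that $|\cos\xi_nR|\geq1/2$. For small $r$ this gives $\Phi_n'(0)\neq0$.
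\end{proof}

\section{Convergence of the solutions}\label{sec:dynamics}

Let $\omega_0$ be admissible, let $\phi=\phi_{\omega_0}$, and let $L_\pm$ be taken at $\omega_0$. We write the proof in the presence of an internal mode. If there is none, take $\Psi=\phi_\omega$, $\Gamma=0$ and $a=\sqrt{\omega_0}/2$, and delete $z$, $v_0$ and $w_0$ everywhere.

Let $\norm{u(0)-\phi}_{H^1}<\delta$. We denote by $\eps$ any quantity tending to zero with $\delta$, uniformly in time. Two large parameters $A$ and $L$ will be fixed before $\delta$. Constants depend on them only when this is indicated.

\subsection{Modulation}

We write
\[
u(t,x+\sigma)=e^{i(\Theta+bx)}\big(\Psi(\omega,z)+\eta\big)(x),
\]
where $\Theta,\sigma,b,\omega,z$ depend on $t$. Let
\begin{gather*}
(\psi_1,\dots,\psi_6)=(\Psi,\ x\Psi,\ i\Psi_x,\ -i\partial_\omega\Psi,\ -i\partial_{\Re z}\Psi,\ -i\partial_{\Im z}\Psi),\\
m_1=\dot\Theta-b\dot\sigma+b^2-\omega,\quad m_2=\dot b,\quad m_3=\dot\sigma-2b,\quad m_4=\dot\omega,\quad m_5+im_6=\dot z-i\mu z .
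\end{gather*}
At $(\omega_0,0)$ the functions $\psi_j$ become $(\psi_j^0)=(\phi,x\phi,i\phi',-i\partial_\omega\phi,-iv_0,-w_0)$. We have $\langle\phi,v_0\rangle=\langle\partial_\omega\phi,w_0\rangle=0$, whereas $\langle\phi,\partial_\omega\phi\rangle$, $\langle x\phi,\phi'\rangle$ and $\langle v_0,w_0\rangle$ are non-zero. The matrix $\langle\psi_j^0,i\psi_k^0\rangle$ is therefore invertible.

By orbital stability and the implicit function theorem, we can choose $C^1$ parameters such that, for all $t$,
\begin{equation}\label{eq:orth}
\langle\eta,\psi_j^0\rangle=0\quad(1\leq j\leq6),\qquad\norm{\eta}_{H^1}+|b|+|\omega-\omega_0|+|z|\leq\eps .
\end{equation}
By \eqref{eq:Psi}, and with $\Gamma=\Gamma(\omega(t),z(t))$,
\begin{equation}\label{eq:eta}
i\eta_t+\eta_{xx}=(\omega+m_1+m_2x+im_3\partial_x)\eta-f(\Psi+\eta)+f(\Psi)-\Gamma\delta_0+\sum_jm_j\psi_j=:F .
\end{equation}
Let $\zeta=e^{-\langle x\rangle/A}$, and define
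\[
\cN^2=\norm{(\zeta\eta)_x}_{L^2}^2+|\eta(0)|^2,\qquad\cN_0^2=\norm{e^{-a|x|/4}\eta}_{L^2}^2+|\eta(0)|^2 .
\]
Since $|\zeta\eta|\leq C\langle x\rangle^{1/2}\cN$, for large $A$ we have
\begin{equation}\label{eq:local}
\cN_0+\norm{e^{-a|x|/4}\eta_x}_{L^2}+\norm{\eta_x}_{L^2(|x|\leq2A)}+A^{-1}\norm{\eta}_{L^2(|x|\leq2A)}\leq C\cN .
\end{equation}

Let $\cL\eta=L_+\Re\eta+iL_-\Im\eta$. Each $\cL(i\psi_k^0)$ belongs to the real span of the $\psi_j^0$. Let $\psi$ be the element of this span such that $\langle\delta_0-\psi,i\psi_k^0\rangle=0$ for all $k$. It is a real combination of $\phi$ and $w_0$. Pairing \eqref{eq:eta} with $i\psi_k^0$ and using \eqref{eq:orth}, we find
\begin{equation}\label{eq:mod}
|m|\leq C|\Gamma|+\eps\cN,\qquad\Big|\sum_jm_j\psi_j-\Gamma\psi\Big|\leq\eps(\cN+|\Gamma|)\,e^{-a|x|/2}.
\end{equation}

\subsection{The virial estimate}\label{sec:virial}

\begin{lemma}\label{lem:virial}
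For all $t_1<t_2$,
\[
\int_{t_1}^{t_2}\cN^2\,dt\leq C_A\eps+C\int_{t_1}^{t_2}(\cN_0^2+\Gamma^2)\,dt .
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be smooth and bounded together with its derivatives, with $\varphi(0)=0$. Set $\cI_\varphi=\Im\int\varphi\bar\eta\eta_x$ and $\cM_\varphi=\int\varphi|\eta|^2$. Then
\begin{align}
\dot\cI_\varphi&=2\int\varphi'|\eta_x|^2-\frac12\int\varphi'''|\eta|^2+\langle F,2\varphi\eta_x+\varphi'\eta\rangle,\label{eq:I}\\
\dot\cM_\varphi&=2\Im\int\varphi'\bar\eta\eta_x+2\Im\int\varphi\bar\eta F.\label{eq:M}
\end{align}
These formulas follow from the local conservation laws for $u$. The cross terms with $\Psi$ are differentiable because $\varphi(0)=0$, so that $\varphi\Psi_x\in H^1$.

In the last term of \eqref{eq:I}, the parts of $F$ contribute as follows.
\begin{itemize}
\item The term $(\omega+m_1)\eta$ gives zero.
\item The term $m_2x\eta$ gives $-m_2\cM_\varphi$.
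\item The term $im_3\eta_x$ gives $-m_3\Im\int\varphi'\bar\eta\eta_x$.
\item The term $-f(\eta)$ gives $O(\int|\varphi'||\eta|^3)$.
\item Assume $|\varphi|\leq C|x|$ and $|\varphi'|\leq C$. Since $|f(\Psi+\eta)-f(\Psi)-f(\eta)|\leq C|\Psi||\eta|$, all the other terms give $O\big((\cN_0+|\Gamma|+|m|)\cN\big)$.
\end{itemize}

First take $\varphi(x)=\int_0^x\zeta^2$ and let $\tilde\eta=\zeta\eta$. The first two terms of \eqref{eq:I} add up to
\[
2\norm{\tilde\eta_x}_{L^2}^2+\int(\log\zeta)''|\tilde\eta|^2\geq(2-CA^{-1})\cN^2-2|\eta(0)|^2 .
\]
The contribution of $m_3$ is at most $|m_3|\norm{\tilde\eta}_{L^2}\cN\leq\eps|m_3|\cN$. For the cubic term we argue as in \cite{KMM}. Let $J=\int e^{|x|/A}|\tilde\eta|^3$. An integration by parts on each half-line gives
\[
J\leq3A\int e^{|x|/A}|\tilde\eta|^2|\tilde\eta_x|\leq3A\norm{\eta}_{L^\infty}^{1/2}J^{1/2}\cN .
\]
Hence $\int\zeta^2|\eta|^3\leq CJ\leq CA^2\eps\cN^2$. Altogether,
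\begin{equation}\label{eq:I2}
\dot\cI_\varphi\geq\tfrac32\cN^2-C(\cN_0^2+\Gamma^2)-m_2\cM_\varphi .
\end{equation}

The last term is not localized, and we remove it by means of the momentum. Fix $\varphi_1$ with values in $[0,1]$, equal to $0$ near the origin and to $1$ for $|x|\geq1$. By \eqref{eq:I} and \eqref{eq:M},
\begin{equation}\label{eq:outer}
|\dot\cI_{\varphi_1}+m_2\cM_{\varphi_1}|+|\dot\cM_{\varphi_1}|\leq C(\cN^2+\Gamma^2).
\end{equation}
The conserved momentum can be written
\begin{equation}\label{eq:momentum}
\Im\int\bar uu_x=b\norm{u}_{L^2}^2+\cI_{\varphi_1}+\ell,\qquad\ell=2\Im\int\bar\eta\Psi_x+\Im\int(1-\varphi_1)\bar\eta\eta_x ,
\end{equation}
and $|\ell|\leq C\min(\eps,\cN)$. Let $\mathcal Q=\cM_\varphi/(\norm{u}_{L^2}^2-\cM_{\varphi_1})$, so that $|\mathcal Q|\leq C_A\eps$. Differentiating \eqref{eq:momentum}, we get
\[
-m_2\cM_\varphi=\mathcal Q\dot\ell+O\big(C_A\eps(\cN^2+\Gamma^2)\big).
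\]
By \eqref{eq:M}, we also have $|\dot{\mathcal Q}|\leq C_A\eps(\cN+|\Gamma|)$. Therefore \eqref{eq:I2} gives
\[
\frac d{dt}(\cI_\varphi-\ell\mathcal Q)\geq\cN^2-C(\cN_0^2+\Gamma^2).
\]
Since $|\cI_\varphi-\ell\mathcal Q|\leq C_A\eps$, the result follows by integration.
\end{proof}

\subsection{The estimate of the forcing}

Fix $\omega_0<\tau_1<\tau_2<(K+1)\lambda_0$, or any $\tau_1>\omega_0$ if there is no mode. For a pair $(v,w)$, let $\Pi(v,w)$ be the vector formed by the integrals of $v$ against $\phi,x\phi,w_0$ and of $w$ against $\phi',\partial_\omega\phi,v_0$. The next lemma says that a point source at a radiating frequency cannot be hidden.

\begin{lemma}\label{lem:obs}
Let $\tau\in\R$, $g\in\mathbb C$ and $H=(H_1,H_2)\in L^1$. Let $(v,w)\in H^1$ be compactly supported and solve
\[
L_+v-\tau w=g(\delta_0-\psi)+H_1,\qquad L_-w-\tau v=H_2 .
\]
Then, with $C$ independent of $\tau$ and of the support,
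\[
\norm{\langle x\rangle^{-1}(v,w)}_{L^\infty}+|g|\leq C\big(\norm{H}_{L^1}+|\Pi(v,w)|+|g|\mathbf 1_{|\tau|\leq\tau_1}\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\tau\geq0$. Let $\kappa=\sqrt{\omega_0}$ and $E=\norm{e^{-\kappa|x|/2}(v,w)}_{L^1}+|g|$. The functions $v_\pm=v\pm w$ satisfy
\[
-v_\pm''+(\omega_0\mp\tau)v_\pm=\nu_\pm,
\]
where the measures $\nu_\pm$ have total variation at most $C(E+\norm H_{L^1})$. As $v_\pm$ has compact support, the explicit solution formulas bound $|v_\pm'|$ and $|\omega_0\mp\tau|^{1/2}|v_\pm|$ by this total variation. It thus suffices to bound $E$.

Suppose that, along a sequence, $E=1$ and the right side of the estimate tends to zero. The pairs $(v,w)$ are uniformly Lipschitz. Along a subsequence they converge locally uniformly, $g$ converges, and $\tau$ converges in $[0,\infty]$. The limit satisfies $E=1$ and $\Pi=0$. For finite $\tau$, it solves the system with $H=0$. We show in each case that it is zero.

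\emph{Case $\tau=\infty$.} The limit of $(v,w)$ is zero. Along the sequence we have $\int\cos(\sqrt{\tau-\omega_0}\,x)\,d\nu_+=0$, which forces $g\to0$.

\emph{Case $\tau<\omega_0$.} Here $g=0$, and the limit is a bounded solution of \eqref{eq:E}. It is a combination of $(\phi',0)$ and $(0,\phi)$, or a multiple of $(v_0,w_0)$. It vanishes since $\Pi=0$.

\emph{Case $\tau=\omega_0$.} Again $g=0$, and $v_-$ is bounded. Along the sequence, for $x>0$, one of the quantities $|v_+'(x)|$ and $|v_+'(x)+|\omega_0-\tau|^{1/2}v_+(x)|$ is at most $|\nu_+|([x,\infty))$. The same holds symmetrically for $x<0$. In the limit $v_+'$ decays exponentially, so $(v,w)$ is bounded. It vanishes since there is no resonance.

\emph{Case $\omega_0<\tau<\infty$.} Integrating from $\pm\infty$ along the sequence, we see that the limit tends to zero at $\pm\infty$. The sources $\phi$ and $w_0$ in the first equation have the smooth decaying solutions
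\[
(0,-\phi/\tau)\qquad\text{and}\qquad(\lambda_0v_0,\tau w_0)/(\lambda_0^2-\tau^2).
\]
Adding a combination of them removes the source $g\psi$. The resulting pair equals $c_\pm(v_f,w_f)(\pm x)$ for $\pm x>0$, and its second component is $C^1$. Lemma \ref{lem:fast} gives both $c_+=c_-$ and $c_+=-c_-$. This pair is therefore zero, so $g=0$ and $(v,w)=0$.
\end{proof}

\begin{proposition}\label{prop:L2}
For small $\delta$, we have $\int_0^\infty(\cN^2+\Gamma^2+|m|^2)\,dt<\infty$.
\end{proposition}

\begin{proof}
Let $T>2$. Let $\varrho(t)$ have values in $[0,1]$, be supported in $[0,T]$ and equal to $1$ on $[1,T-1]$, with $|\varrho'|\leq2$. Let $\chi=\chi_0(x/A)$, where $\chi_0\in C_c^\infty(-2,2)$ is equal to $1$ on $[-1,1]$. Put
\[
\mathcal X^2=\int_0^T(\cN^2+\Gamma^2)\,dt .
\]
The function $Y=\varrho\chi\eta$ satisfies $iY_t-\cL Y=-\varrho\Gamma(\delta_0-\psi)+H$. The term $H$ consists of
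\[
\varrho(2\chi'\eta_x+\chi''\eta),\qquad i\varrho'\chi\eta,\qquad\varrho\Gamma(\chi-1)\psi,
\]
and of terms bounded in $L^2_x$ by $C_A\eps(\cN+|\Gamma|)$ and supported in $|x|\leq2A$. This follows from \eqref{eq:orth}, \eqref{eq:eta}, \eqref{eq:local} and \eqref{eq:mod}.

Denote by a hat the Fourier transform in time. By \eqref{eq:local}, the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\norm{\hat H}_{L^2_\tau L^1_x}\leq CA^{1/2}\norm{\langle x/A\rangle H}_{L^2_{t,x}}\leq(CA^{-1/2}+C_A\eps)\mathcal X+C_A\eps .
\]
Lemma \ref{lem:obs} applies to $v=\widehat{\Re Y}$, $w=-i\,\widehat{\Im Y}$ and $g=\widehat{\varrho\Gamma}$. By \eqref{eq:orth}, we have $|\langle Y,\psi_j^0\rangle|\leq CA^{-1}\cN$. Integrating in $\tau$, we obtain
\begin{equation}\label{eq:smoothing}
\norm{\cN_0}_{L^2(0,T)}+\norm{\Gamma}_{L^2(0,T)}\leq(CA^{-1/2}+C_A\eps)\mathcal X+C_A\eps+C\norm{\widehat{\varrho\Gamma}}_{L^2(|\tau|\leq\tau_1)} .
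\end{equation}

It remains to show that $\Gamma$ has almost no low frequencies. For $t_0\geq0$, consider the frozen forcing
\[
\Gamma^{t_0}(t)=\Gamma\big(\omega(t_0),e^{i\mu(t_0)(t-t_0)}z(t_0)\big).
\]
It is periodic, and its frequencies lie in $|\tau|\geq\tau_2$. The differential of $\Gamma(\omega,z)$ has size $\eps$. By Gronwall's lemma,
\begin{equation}\label{eq:frozen}
|\Gamma(t)-\Gamma^{t_0}(t)|\leq C_L\eps\norm{m}_{L^2(t_0-2L,t_0+2L)}\qquad\text{for }|t-t_0|\leq2L .
\end{equation}

Given $\eps_1>0$, truncating a Schwartz function provides a large $L$ and a kernel $k$ supported in $[-L,L]$ such that $|\hat k|\geq1$ for $|\tau|\leq\tau_1$ and $|\hat k|\leq\eps_1$ for $|\tau|\geq\tau_2$. Let $J=[t_0,t_0+4\pi/\lambda_0]$. This interval contains between one and three periods of $\Gamma^{t_0}$, so
\[
\norm{k*\Gamma^{t_0}}_{L^2(J)}\leq C\eps_1\norm{\Gamma^{t_0}}_{L^2(J)}.
\]
We use \eqref{eq:frozen} on both sides and sum over consecutive intervals $J$. Those which are close to $0$ or to $T$ contribute at most $C_L\eps$. In view of \eqref{eq:mod},
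\[
\norm{\widehat{\varrho\Gamma}}_{L^2(|\tau|\leq\tau_1)}\leq C\norm{k*(\varrho\Gamma)}_{L^2}\leq(C\eps_1+C_L\eps)\mathcal X+C_L\eps .
\]
Together with \eqref{eq:smoothing} and Lemma \ref{lem:virial}, this gives
\[
\mathcal X\leq\big(CA^{-1/2}+C\eps_1+C_{A,L}\eps\big)\mathcal X+C_{A,L}\eps .
\]
Fix $A$ large and $\eps_1$ small, and then take $\delta$ small. We find that $\mathcal X$ is bounded independently of $T$. The bound on $m$ follows from \eqref{eq:mod}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

Assume that $\Gamma(\omega,re^{i\cdot})\not\equiv0$ for all $\omega$ near $\omega_0$ and all small $r>0$, or that there is no internal mode. We show that $\phi_{\omega_0}$ is asymptotically stable.

For a test function $h$, the function $\langle\eta,h\rangle$ is square integrable in time and has a bounded derivative. Hence $\eta(t)\to0$ weakly in $H^1$, and so locally uniformly.

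By Proposition \ref{prop:L2} and \eqref{eq:frozen}, the $L^2$ norm of $\Gamma^{t_0}$ over one period tends to zero as $t_0\to\infty$. Every limit point $(\omega,r)$ of $(\omega(t),|z(t)|)$ thus satisfies $\Gamma(\omega,re^{i\cdot})\equiv0$. Therefore $z(t)\to0$.

By \eqref{eq:outer}, both $\cM_{\varphi_1}$ and $\cI_{\varphi_1}+b\cM_{\varphi_1}$ converge. Now
\[
\norm u_{L^2}^2=\norm{\phi_{\omega(t)}}_{L^2}^2+\cM_{\varphi_1}+o(1),
\]
and the slope is positive, so $\omega(t)$ converges. Since $\ell\to0$, identity \eqref{eq:momentum} shows that $b(t)$ converges as well. This proves asymptotic stability.

Statements (2) and (3) now follow from Proposition \ref{prop:forcing}. For (2), note that $2\lambda_0>\omega_0$ implies $K=1$ and $\lambda_0/\omega_0\notin\mathcal A$.

If the assumption above fails, there are pairs $(\omega,r)$ with $r>0$, arbitrarily close to $(\omega_0,0)$, for which $e^{i\omega t}\Phi(\mu t,|x|)$ solves \eqref{eq:nls}. Its modulus is $\phi_\omega+rv_0\cos\mu t+o(r)$, so it is a breather, and $\phi_{\omega_0}$ is a limit of breathers. Conversely, the modulus of a breather is even and periodic without being constant in time. It cannot converge to a profile, even after translation. A limit of breathers is therefore not asymptotically stable. This proves (1).\qed

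\section{The four cases}\label{sec:cases}

We now deduce Theorem \ref{thm:main}. The signs of the slope are taken from \cite[Theorem 1.1 and Section 5]{KLT}. By Proposition \ref{prop:count}(1), in the ranges considered below, a frequency with positive slope is admissible as soon as there is no resonance and $\omega/\lambda\notin\mathbb N$.

\subsection{The single power case}

The slope is positive for $p<5$. For $p\in(2,5)\setminus\{3\}$, Proposition \ref{prop:count}(2) gives exactly one internal mode. By scaling it has the form $\lambda=\Lambda(p)\omega$. Being a simple isolated eigenvalue, $\Lambda$ is analytic on $(3,5)$. We have $\Lambda<1$, and $\Lambda(p)\to1$ as $p\to3$ by \eqref{eq:lower}. Hence $\Lambda$ is not constant on $(3,5)$, and
\[
\mathcal E=\{p\in(3,5):\Lambda(p)\in\mathcal A\}
\]
is countable. Since $\Lambda(p)>1/2$ for $p\leq9/2$, we have $\mathcal E\subset(9/2,5)$. Case (1) follows from Theorem \ref{thm:general}(3).

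\subsection{The focusing-focusing case}

If $q\leq9/2$, the slope is always positive, $f$ is not polynomial and $2\lambda>\omega$. Case (2a) follows from Theorem \ref{thm:general}(2).

In case (2b), the stable frequencies form an interval with left endpoint $0$. On this interval there is exactly one mode and no resonance, and $\lambda/\omega$ is analytic. As $\omega\to0$, the rescaled profile $\omega^{-1/(p-1)}\phi_\omega(x/\sqrt\omega)$ converges to the profile of the single power $p$. Thus $\lambda/\omega\to\Lambda(p)$, where we set $\Lambda(3)=1$ in accordance with \eqref{eq:lower}. Since $\Lambda(p)\notin\mathcal A$, the function $\lambda/\omega$ takes values in $\mathcal A$ only on a countable set. We conclude by Theorem \ref{thm:general}(3).

\subsection{The cases with one defocusing power}

In case (3), the slope is always positive, and $\phi_\omega(0)$ increases from $0$ with $\omega$. So \eqref{eq:range} defines an interval $I$ with left endpoint $0$. In case (4), the stable frequencies form an interval $I$ with right endpoint $+\infty$.

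At this endpoint, the rescaled profile converges to the profile of a single power $d$, with $d=p$ in case (3) and $d=q$ in case (4). We have $d\notin\mathcal E\cup\{3\}$ and $d<5$, so $f$ is not polynomial. Near the endpoint there is an internal mode, with $\lambda/\omega\to\Lambda(d)$. By Proposition \ref{prop:count}(1), there is then no resonance.

For $\tau=\omega$, the solutions of \eqref{eq:E} which are bounded at $+\infty$ form a two dimensional space depending analytically on $\omega$. The resonant frequencies are thus locally the zeros of an analytic function. Since they avoid a neighborhood of the endpoint, they form a discrete subset of $I$.

Finally, consider a connected component of the open set of $\omega\in I$ having an internal mode. On it, $\lambda/\omega$ is analytic. If this function is constant, the component is closed in $I$. It is then equal to $I$, and the constant is $\Lambda(d)\notin\mathcal A$. Otherwise, $\lambda/\omega\in\mathcal A$ only on a countable subset of the component. Theorem \ref{thm:general}(2) and (3) now give cases (3) and (4).\qed

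\end{document}
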